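\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Sp}{\mathbb S^2}
\newcommand{\bn}{\mathbf n}\newcommand{\lb}{\bar\lambda}\newcommand{\la}{\lessapprox}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}\newcommand{\cV}{\mathcal V}\newcommand{\fs}{\mathfrak s}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}\newcommand{\ti}{\tilde h}
\newcommand{\Rat}{\mathrm{Rat}}\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
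\theoremstyle{remark}\newtheorem{rem}{Remark}[section]

\begin{document}

\begin{abstract}
We study energy critical wave maps from $\R^{2+1}$ into $\Sp$ without any symmetry assumption. We prove that every bubble tree made of holomorphic spheres, with any number of bubbles, any branching pattern and any rational maps as profiles, is formed by a finite energy solution that blows up in finite time. The convergence holds in continuous time, and the energy can be taken arbitrarily close to that of the tree. This follows from a stronger statement: the shape of a collapsing wave map can be made to follow any continuous path of rational maps of a given degree. We steer the shape by the radiation pressure of a sequence of incoming wave packets with small total energy.
\end{abstract}

\title[Holomorphic bubble trees for wave maps]{Every holomorphic bubble tree occurs in finite time blow-up of wave maps}
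\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

We ask which bubble trees can form at a singularity of a wave map $u:\R^{2+1}\to\Sp\subset\R^3$ when no symmetry is imposed. The equation and its conserved energy are
\begin{equation}\label{WM}
\Box u=(|\nabla u|^2-|u_t|^2)u,\quad \Box=\partial_t^2-\Delta,\qquad E(u)=\tfrac12\int|u_t|^2+|\nabla u|^2\,dx .
\end{equation}
Identify $\R^2$ with $\C$, and $\Sp$ with the Riemann sphere through $\Sigma(\xi)=(2\xi,1-|\xi|^2)/(1+|\xi|^2)$. The static solutions of finite energy are the rational maps and their conjugates. A rational map of degree $d$ has energy $4\pi d$. Let $\Rat_d$ be the space of rational maps of degree $d$ that send $\infty$ to $\bn=\Sigma(0)$.

A \emph{holomorphic bubble tree} consists of a finite tree with root $0$, a rational map $\cQ_j$ for each vertex $j$, and a point $y_j\in\C$ for each $j\ne0$. Writing $j'$ for the parent of $j$, we require that siblings have different points $y_j$, and that $\cQ_j(\infty)=\cQ_{j'}(y_j)$. Constant maps are allowed; they describe clusters of bubbles. The degree of the tree is $\sum_j\deg\cQ_j$. These trees are the limits of sequences of rational maps, see \cite{Pa}. Our main result is that all of them occur.

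\begin{thm}\label{thm:tree}
Let a holomorphic bubble tree of degree $d\geq1$ and a number $\varepsilon>0$ be given. There are $t_0>0$, a finite energy solution $u$ of \eqref{WM} on $(0,t_0]\times\R^2$ with $E(u)<4\pi d+\varepsilon$, and continuous centres $x_j(t)$ and length scales $\lambda_j(t)$, such that
\[
\lim_{t\to0}\Big(\|u_t\|_{L^2(|x|\le t)}+\Big\|\nabla\Big[u(t)-\sum_j\cQ_j\Big(\frac{\cdot-x_j(t)}{\lambda_j(t)}\Big)\Big]\Big\|_{L^2(|x|\le t)}\Big)=0 .
\]
Here $x_0=0$ and $\lambda_0=e^{-1/t}$, while for $j\neq0$ we have, as $t\to0$,
\[
\lambda_j/\lambda_{j'}\to0,\qquad (x_j-x_{j'})/\lambda_{j'}\to y_j .
\]
\end{thm}

We deduce this from the following theorem, in which the path need not converge or stay in a compact set.

\begin{thm}\label{thm:path}
Let $d\geq 1$, let $\gamma:[0,\infty)\to\Rat_d$ be continuous, and let $\varepsilon>0$. There are $t_0>0$, a decreasing bijection $s:(0,t_0]\to[0,\infty)$, and a finite energy solution $u$ of \eqref{WM} on $(0,t_0]\times\R^2$, equal to $\bn$ for large $|x|$, such that $E(u)<4\pi d+\varepsilon$ and
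\[
\lim_{t\to0}\Big(\|u_t\|_{L^2(|x|\le t)}+\big\|\nabla\big[u(t)-\gamma_{s(t)}(e^{1/t}\,\cdot)\big]\big\|_{L^2(|x|\le t)}\Big)=0 .
\]
\end{thm}

\begin{cor}\label{cor}
For each $d\geq1$ there is a single finite energy solution that forms, along suitable sequences $t_n\to0$, every holomorphic bubble tree of degree $d$ with $\cQ_0(\infty)=\bn$.
\end{cor}

\begin{rem}
A map of degree $d$ satisfies $E-4\pi d=\frac12\int|u_t|^2+|\partial_1u+u\times\partial_2u|^2$, and a bubble of negative degree contributes at least $8\pi$ to this integral. Below the energy $4\pi(d+2)$, therefore, only bubbles of positive degree can form. Theorem~\ref{thm:tree} shows that there is no further restriction on trees of such bubbles at rest.
\end{rem}

\begin{rem}
We do not treat trees containing both orientations, so our theorems do not contain the one in \cite{KP}. We do not prescribe the rates at which the ratios $\lambda_j/\lambda_{j'}$ vanish, and we claim no regularity beyond the energy class.
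\end{rem}

\subsection{Previous results}
Tao \cite{Tao} and Tataru \cite{Tat} developed the small energy theory of \eqref{WM}. A harmonic sphere bubbles off at every singularity, by Struwe \cite{St03} in the equivariant case and by Sterbenz and Tataru \cite{ST} in general. Grinis \cite{Gr} decomposed general solutions into bubbles inside the light cone, along a sequence of times. Duyckaerts, Jia, Kenig and Merle \cite{DJKM} described blow-up just above the least energy. For equivariant maps, soliton resolution is proved in \cite{DKMM,JL}. These results do not say which configurations occur.

Equivariant blow-up with one bubble was constructed in \cite{KST,RoSt,RR}. For $2$-equivariant maps, Jendrej and Krieger \cite{JK} obtained two concentric bubbles in finite time. Krieger and Palacios \cite{KP} obtained any number of them, and thus realised all alternating configurations in that class. Their paper is the starting point of this one. Hwang and Kim \cite{HK} constructed infinite time towers in the classes $k\ge3$. An equivariant tree is a chain, all its profiles are $z^k$ up to symmetries, and consecutive bubbles have opposite orientations. In particular, no holomorphic tree with two or more bubbles can occur in an equivariant class.

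Without symmetry, Krieger, Miao and Schlag \cite{KMS} proved a stability theorem for the degree one solutions of \cite{KST}. Recently Colbrook \cite{Col} constructed smooth solutions that concentrate, at the same scale $e^{-1/t}$ as ours, on a prescribed immersed minimal sphere in a closed target. He assumes that the translations span the $L^2$ kernel of the Jacobi operator, which for the target $\Sp$ means degree one. In degree $d$ this kernel has dimension $4d-2$, and controlling it is our main task. Engelstein and Mendelson \cite{EM} found a target for which the bubble depends on the sequence of times. To our knowledge, Theorem~\ref{thm:tree} is new even for a single general rational map of degree two.

Several of our tools come from earlier work. Slow motion along rational maps goes back to Ward \cite{Wa}. A slowly varying linear wave is used to drive the scale of a degree one bubble in \cite{JLR,Pi}. The factorisation of the linearised operator is central in \cite{RoSt,RR}, and relative energy estimates for wave maps appear in \cite{St99}. Radiation pressure on solitons has been studied formally in physics, for instance in \cite{FLR}. Control of one dimensional wave maps by external forces is studied in \cite{CKX}; here there is no external force, and the controls are part of the initial data.

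\subsection{Notation}
We write $r=|x|$, $z=x_1+ix_2$, $B_R=\{r\le R\}$ and $\jb y=(1+|y|^2)^{1/2}$. The symbol $\nabla$ is the spatial gradient, $\partial$ is any space-time derivative, and repeated spatial indices are summed. We fix a smooth even function $0\le\chi\le1$ that equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$. For $Q\in\Sp$, $P_Q$ is the orthogonal projection onto $T_Q\Sp$. We put $\iota(\xi)=(2\xi,0)\in T_\bn\Sp$ for $\xi\in\C$. The relation $A\lesssim B$ means $A\le CB$. A weaker relation $\la$ is defined in Section~\ref{sec:bounds}.

\section{Starting point}

We use the following part of the small energy theory.

\begin{thm}[\cite{Tao,Tat}]\label{thm:small}
There are $e_0>0$ and $s_0\in(0,1)$ with the following properties. Smooth data of energy at most $e_0$, constant outside a compact set, have global smooth solutions. The solution map extends continuously to finite energy data of energy at most $e_0$, and then $\partial u\in C_tL^2_x$. The distance between two such solutions in $\dot H^{s_0}\times\dot H^{s_0-1}$ is at most a constant times its initial value.
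\end{thm}

As usual, a \emph{finite energy solution} is a map with $\partial u\in C_tL^2_x$ that agrees near each point with one of these small solutions.

\begin{lem}\label{lem:cauchy}
There is $e_1>0$ such that the following holds for smooth solutions that equal $\bn$ outside a fixed disc.
\begin{enumerate}
\item If the energy at time $t$ is at most $e_1$ on every disc of radius $R$, then the solution stays smooth up to time $t+R/4$.
\item If a sequence of solutions satisfies this bound at all times of a compact interval, with a common $R$, then a subsequence converges to a finite energy solution, weakly in the energy space at each time.
\end{enumerate}
\end{lem}

\begin{proof}
In a given disc, choose a concentric circle of radius in $(R/2,R)$ on which $R\int|\nabla u|^2\lesssim e_1$. On this circle $u$ is within $O(\sqrt{e_1})$ of a constant. Interpolate radially to that constant, project to $\Sp$, cut off the velocity, and mollify near the circle. This gives smooth data of energy $O(e_1)$, unchanged on the disc of radius $R/2$ and constant outside the disc of radius $2R$. Finite speed of propagation proves (1).

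For (2), first extract a limit in $C_tL^2_x$. Along a further subsequence the same constant can be used in all the extensions. The extended data then converge in $\dot H^{s_0}\times\dot H^{s_0-1}$ along a subsequence, by Rellich's theorem. By Theorem~\ref{thm:small}, their solutions converge to the small solution with the limiting data.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree} and Corollary~\ref{cor}, assuming Theorem~\ref{thm:path}]
Rotate the target so that $\cQ_0(\infty)=\bn$. Choose a M\"obius coordinate on it in which $\bn=0$ and all $\cQ_j(\infty)$ are finite. For small $\epsilon>0$, put $\mu_j=\epsilon^{\operatorname{depth}(j)}$, $z_0=0$, $z_j=z_{j'}+\mu_{j'}y_j$, and
\[
\cQ_j^\epsilon(z)=\cQ_j\big((z-z_j)/\mu_j\big),\qquad \gamma^\epsilon=\sum_j\big(\cQ^\epsilon_j-\cQ_j(\infty)\big),
\]
where the sum is taken in this coordinate. Then $\gamma^\epsilon$ is rational of degree at most $d$.

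Put $z=z_j+\mu_jy$, with $y$ away from the points of the children of $j$, and let $\epsilon\to0$. The terms belonging to ancestors of $j$ telescope to $\cQ_j(\infty)$, and all others except the $j$-th tend to zero. Hence $\gamma^\epsilon(z_j+\mu_jy)\to\cQ_j(y)$.

Now regard all maps as $\R^3$-valued. The gradients $\nabla\cQ_j^\epsilon$ are asymptotically orthogonal, and $\jb{\nabla\gamma^\epsilon,\nabla\cQ_j^\epsilon}\to8\pi\deg\cQ_j$ by weak convergence. Thus
\[
\Big\|\nabla\gamma^\epsilon-\sum_j\nabla\cQ_j^\epsilon\Big\|_{L^2}^2=8\pi(\deg\gamma^\epsilon-d)+o(1).
\]
So $\gamma^\epsilon\in\Rat_d$ for small $\epsilon$, and the left side tends to zero. Apply Theorem~\ref{thm:path} with $\epsilon=\epsilon_0e^{-s}$.

For the corollary, note that $\Rat_d$ is connected, and take a path that visits each point of a countable dense set at arbitrarily late times.
\end{proof}

\section{Outline of the inductive procedure}

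Put
\[
\lambda=e^{-1/t},\qquad \ell=\lambda'/\lambda=t^{-2},\qquad v=\lambda'=\ell\lambda .
\]
We solve \eqref{WM} forward from a very small time $t_*$, so that the profile expands, and let $t_*\to0$ at the end. The solution stays close to a rational map of size $\lambda$ whose parts move with speed $O(v)$. The correction must be $o(v)$ in the energy norm, since otherwise it would change the shape. There are three ingredients.

First, the acceleration of the rational map has a component in the $L^2$ kernel of the linearised operator, and linear waves are orthogonal to that kernel. At second order, however, a wave packet of energy about $v$ changes the velocity of the shape by about $v$. In Section~\ref{sec:kick} we show that every direction in the kernel can be reached in this way. The total energy spent is of the order of $\int\ell v\,dt$, which is small.

Second, a packet that reaches the origin at time $t_i$ is supported, before that time, near $t+r=t_i$. It can be placed in the data at time $t_*$ without changing the solution in earlier backward cones. We can therefore choose the packets inductively, each according to the state produced by its predecessors.

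Third, the motion of the profile creates terms in the energy identity that are quadratic in the correction, with coefficients of size $\ell$. Gronwall's inequality would lose a power of $\lambda$. These terms are localised near the profile, and the correction disperses on the much shorter time scale $\lambda$. In Section~\ref{sec:energy} we use the RAGE theorem to show that their time averages vanish.

All constants may degenerate along $\gamma$. We compensate by traversing $\gamma$ slowly enough.

\section{Spectral theory of the linearised operator}

\subsection{Jacobi fields}
Let $\cM\subset\C^{2d}$ be the open set of coefficients $a$ of coprime polynomials $\fp,\fq$, with $\fq$ monic of degree $d$ and $\deg\fp=d-1$. Let $a_1\neq0$ be the leading coefficient of $\fp$, and put $Q_a=\Sigma(\fp/\fq)$. Thus $\cM$ is the complement of a complex hyperplane in $\Rat_d$. In proving Theorem~\ref{thm:path} we may therefore assume that $\gamma$ is a smooth path in $\cM$, after a perturbation that tends to zero in $\dot H^1$ as $s\to\infty$.

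Let $Z_a[b]$ be the derivative of $Q_a$ in the direction $b\in\C^{2d}$. Then
\begin{equation}\label{tail}
Q_a(y)=\bn+\iota(a_1/y)+O(|y|^{-2}),\qquad Z_a[b](y)=\iota(b_1/y)+O(|b||y|^{-2}).
\end{equation}
These expansions may be differentiated in $y$ and in $a$.

Write $Q=Q_a$ and $\Lambda=|\nabla Q|^2$, so that $\Delta Q=-\Lambda Q$. On fields $\psi\perp Q$ we have the complex structure $J=Q\times$ and the covariant derivatives $D_j=P_Q\partial_j$. They satisfy $[D_1,D_2]=-\frac12\Lambda J$. With $\cA=D_1+JD_2$, the linearised operator is
\begin{equation}\label{L}
\cL=\cA^*\cA=-D_jD_j-\tfrac12\Lambda,\qquad \cL\psi=-\Delta\psi-\Lambda\psi-2(\nabla Q\cdot\nabla\psi)Q .
\end{equation}
For tangent $\psi\in H^1(\R^2\cup\{\infty\})$ we have $\int|\nabla\psi|^2-\Lambda|\psi|^2=\|\cA\psi\|_{L^2}^2$. The null space of this form consists of the holomorphic sections of $Q^*T\Sp$, a line bundle of degree $2d$. It has real dimension $4d+2$, and so it equals
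\[
\cJ_a=\{Z_a[b]+\varpi\times Q:\ b\in\C^{2d},\ \varpi\perp\bn\}.
\]
The $L^2$ kernel of $\cL$ is $\{Z_a[b]:b\in\cN\}$, where $\cN=\{b:b_1=0\}$. We shall impose the conditions
\begin{equation}\label{orth}
\int\chi(2|y|)\,f\cdot Z\,dy=0\qquad\text{for all }Z\in\cJ_a .
\end{equation}

\begin{lem}\label{lem:coer}
Let $K\subset\cM$ be compact. For $a\in K$, $R_0(K)\le R\le\infty$, and $f:B_R\to\R^3$ satisfying \eqref{orth},
\begin{align}
\|f\|_{H^1(B_1)}+\sup_{0<r<R}\frac{\|f(r\,\cdot)\|_{L^4(\mathbb S^1)}}{(1+|\log r|)^{1/2}}&\le C_K\|\nabla f\|_{L^2(B_R)},\label{circle}\\
\|\nabla f\|_{L^2(B_R)}^2\le C_K\int_{B_R}\big(|\nabla f|^2-\Lambda|f|^2\big)&+C_K'\|\jb y^{-2}f\cdot Q\|^2_{L^2(B_R)} .\label{coer}
\end{align}
\end{lem}

\begin{proof}
For a constant vector $c$ we have $P_Qc\in\cJ_a$, so no nonzero constant satisfies \eqref{orth}. This gives the Poincar\'e inequality on $B_1$. The trace theorem and radial integration of the circular means give the rest of \eqref{circle}.

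If \eqref{coer} fails, there are $a_n\to a$, $R_n\to\infty$ and $f_n$ with $\|\nabla f_n\|_{L^2}=1$, for which the integral plus $n$ times the last squared norm is at most $1/n$. By \eqref{circle}, a subsequence of $\jb y^{-2}f_n$ converges strongly in $L^2$. The limit $f$ is tangent, satisfies \eqref{orth}, and has $\|\cA f\|_{L^2}^2\le0$. So $f=0$. Then $\int\Lambda|f_n|^2\to0$, which is a contradiction.
\end{proof}

In the variables $(\psi_\tau,\cA\psi)$, the equation $\psi_{\tau\tau}+\cL\psi=0$ is generated by the operator
\[
\cD=\begin{pmatrix}0&-\cA^*\\ \cA&0\end{pmatrix},
\]
which is skew-adjoint on $L^2\times L^2$. Since $\cA\cA^*=-D_jD_j+\frac12\Lambda>0$, we have $\ker\cD=\ker_{L^2}\cL\times\{0\}$. In a unit frame, $\cL$ is a two dimensional Pauli operator with a smooth magnetic field of size $O(|y|^{-4})$. Such operators have no positive eigenvalues \cite{AHK}. Hence $0$ is the only eigenvalue of $\cD$, and the RAGE theorem \cite{RS} gives
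\begin{equation}\label{RAGE}
\lim_{S\to\infty}\frac1S\int_0^S\|\mathcal Ce^{\tau\cD}f\|\,d\tau=0\qquad\text{for }f\perp\ker\cD\text{ and }\mathcal C\text{ compact.}
\end{equation}

\subsection{Wave packets}
For $\varphi\in C_c^\infty(\R)$, $g\in C_c^\infty(\R^2;\R^3)$ and large $\omega$, we call
\begin{equation}\label{packet}
\psi(\tau)=e^{-\tau J\sqrt\cL}\,\varphi(\sqrt\cL-\omega)P_Qg
\end{equation}
a \emph{wave packet}. It solves $\psi_{\tau\tau}+\cL\psi=0$.

\begin{lem}\label{lem:packet}
Let $K\subset\cM$ be compact, $a\in K$ and $\omega\ge\omega_0(K,\varphi)$. For all $n,j\geq0$,
\begin{align}
\|\jb y^{-n-1}(D/\omega)^j\psi(\tau)\|_{L^2}&\lesssim\jb\tau^{-n}\|\jb y^{n+1}g\|_{L^2},\label{LD}\\
|\partial^j\psi(\tau,y)|&\lesssim\jb y^{-1/2}\jb{|\tau|-|y|}^{-n}.\label{shell}
\end{align}
The constants do not depend on $a$, and those in \eqref{LD} do not depend on $\omega$ or $g$.
\end{lem}

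\begin{proof}
We write $i$ for $J$ and use the following theorem of Jensen, Mourre and Perry \cite{JMP}. Let $H$ and $A$ be self-adjoint. Assume that $e^{isA}$ acts boundedly on the domain of $H$, locally uniformly in $s$, and that all iterated commutators of $H$ with $A$ are $H$-bounded. Assume also that $1_I(H)i[H,A]1_I(H)\ge\frac121_I(H)$ for an open interval $I$. Then $\jb A^{-n}(H-\zeta)^{-n}\jb A^{-n}$ is bounded uniformly for nonreal $\zeta$ with real part in a compact subinterval of $I$. The bound depends only on $n$, the intervals, and finitely many commutator norms.

Take $H=(\cL-\omega^2)/2\omega$ and $A=-i(y\cdot D+1)/\omega$. The $j$-th commutator of $\cL$ with $y\cdot D$ is $2^j\cL$ plus a first order operator with bounded coefficients, and $\|D\jb H^{-1}\|\lesssim\omega$. So the commutators of $H$ with $A$ are uniformly $H$-bounded, and $(i[H,A]-1)\jb H^{-1}=O(1/\omega)$. The theorem thus applies on any bounded interval, uniformly in $a\in K$ and large $\omega$.

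We have $\sqrt\cL-\omega=f_\omega(H)$, where $f_\omega(x)\to x$ in $C^\infty_{loc}$. Stone's formula and $n$ integrations by parts give the decay $\jb\tau^{-n}$ with weights $\jb A^{-n-1}$ on both sides. The iterated commutators of $H$ with $y$ are also uniformly $H$-bounded. Hence $\jb y^{-n-1}(D/\omega)^j\tilde\varphi(H)\jb A^{n+1}$ is uniformly bounded for $\tilde\varphi\in C_c^\infty$, and $\psi(0)$ is a Schwartz function. This proves \eqref{LD}.

Now fix $\omega$ and $g$, and let $\tau\ge1$; negative times are treated in the same way. By \eqref{LD}, all derivatives of $\psi$ decay faster than any power of $\tau$ in $|y|\le\tau^{1-\kappa}$, for each $\kappa>0$. Let $\Gamma$ range over the translations, the rotation, the boosts and the scaling field, and put $E_n=\sum_{j\le n}\|\partial\Gamma^j\psi\|_{L^2}$. We commute $\Gamma^j$ with
\[
\Box\psi=\Lambda\psi+2(\nabla Q\cdot\nabla\psi)Q .
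\]
For $|y|\ge\tau^{1-\kappa}$ and $\kappa=\kappa(n)$ small, the coefficients of $\nabla\psi$ and $\psi$ are $O(\tau^{-3/2})$ and $O(\tau^{-3})$ respectively, together with $n$ of their $\Gamma$-derivatives. Therefore
\[
E_n'\lesssim\tau^{-3/2}E_n+\tau^{-3}\int_0^\tau E_n+\tau^{-2},
\]
so $E_n$ is bounded. The Klainerman--Sobolev inequality and the bound $\jb{|\tau|-|y|}^n|\partial^nf|\lesssim\sum_{j\le n}|\Gamma^jf|$, see \cite{Ho}, give \eqref{shell} for $j>n$. Finally, $\psi=\partial_\tau^{n+1}\tilde\psi$ for another wave packet $\tilde\psi$, which gives \eqref{shell} for all $j$.
\end{proof}

\section{Approximate solution, part I: the mechanism driving the shape}\label{sec:kick}

Suppose that $\psi_{\tau\tau}+\cL\psi=0$. The quadratic part of the error made by $(Q+\psi)/|Q+\psi|$ in \eqref{WM} is
\begin{equation}\label{N}
N(\psi)=2(\psi\cdot\partial_j\psi)\partial_jQ-2(\partial_jQ\cdot\partial_j\psi)\psi=\big(\bar\psi\,\partial_jQ-\psi\,\overline{\partial_jQ}\big)D_j\psi .
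\end{equation}
In the last expression, tangent vectors are written as complex numbers in a unit frame. Under \eqref{shell} we have $\|N(\psi(\tau))\|_{L^2}\lesssim\jb\tau^{-5/2}$. The total effect of this force on the linear flow is
\[
\cK_a(\psi)=\int_\R e^{-\tau\cD}\big(N(\psi(\tau)),0\big)\,d\tau .
\]
Let $(k_a(\psi),0)$ be its projection onto $\ker\cD$. Thus $\jb{k_a(\psi),Z}=\int\jb{N(\psi),Z}\,d\tau$ for $Z\in\ker_{L^2}\cL$.

\begin{lem}\label{lem:sign}
For each $a\in\cM$ and each nonzero $Z\in\ker_{L^2}\cL$, there are wave packets, with $\varphi$ fixed and $\omega$ arbitrarily large, such that $\jb{k_a(\psi),Z}>0$.
\end{lem}

\begin{proof}
{\it (1) The one-form $\Theta=J\,dQ\cdot Z$ is not closed.} The form $-d\Theta$ is the variation, in the direction $Z$, of the pulled back area form. That area form is $\Delta\log(|\fp|^2+|\fq|^2)\,dy$. Let $Z$ correspond to the variations $\dot\fp,\dot\fq$, so that $\deg\dot\fp\le d-2$ and $\deg\dot\fq\le d-1$. If $d\Theta=0$, then the variation of $\log(|\fp|^2+|\fq|^2)$ is harmonic and vanishes at infinity. Hence
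\[
\bar\fp\,\dot\fp+\bar\fq\,\dot\fq+\fp\,\bar{\dot\fp}+\fq\,\bar{\dot\fq}=0
\]
as a polynomial in $y,\bar y$. The coefficient of $\bar y^d$ gives $\dot\fq=0$. That of $\bar y^{d-1}$ then gives $\bar a_1\dot\fp=0$. So $Z=0$, a contradiction.

{\it (2) Choice of a line.} The form $\Theta$ is $O(\jb y^{-4})$, together with its derivatives. If its integral over every line vanished, then by differentiating in the normal direction we would find that the Radon transform of $d\Theta$ vanishes. This contradicts (1). So for some unit vector $\theta$, the bounded continuous function
\[
I(y)=\int_\R\theta_j\,(J\partial_jQ\cdot Z)(y+\tau\theta)\,d\tau
\]
is nonzero somewhere. Replacing $\theta$ by $-\theta$ if necessary, we may assume that it is positive on an open set. Take a tangent field $0\neq g\in C_c^\infty$ supported there. If $0\le\varphi\le1$ equals $1$ on a long enough interval about $0$, then $g_0=\varphi(-J\theta\cdot D)g$ satisfies $\int|g_0|^2I>0$.

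{\it (3) The high frequency limit.} Let $\psi_\omega$ be the packet \eqref{packet} with $e^{\omega(\theta\cdot y)J}g$ in place of $g$. Conjugation by $e^{\omega(\theta\cdot y)J}$ turns $H$ into $-J\theta\cdot D+\cL/2\omega$. This converges to $-J\theta\cdot D$ on the core $C_c^\infty$, hence in the strong resolvent sense. Therefore, for each $\tau$,
\[
e^{-\omega(\theta\cdot y-\tau)J}\psi_\omega(\tau)\longrightarrow e^{-\tau\theta\cdot D}g_0\quad\text{in }L^2 .
\]
The limit has modulus $|g_0|(y-\tau\theta)$. After removal of the same phase, $\omega^{-1}D_j\psi_\omega-\theta_jJ\psi_\omega$ is bounded in $L^2$ and tends to zero weakly.

By \eqref{N}, $N(\psi)+N(J\psi)=2(\bar\psi D_j\psi)\partial_jQ$. Estimate \eqref{LD} with $n=1$ bounds $\omega^{-1}\jb{N(\psi_\omega)+N(J\psi_\omega),Z}$ by $C\jb\tau^{-2}$. By dominated convergence,
\[
\frac1{2\omega}\big\langle k_a(\psi_\omega)+k_a(J\psi_\omega),Z\big\rangle\longrightarrow\int|g_0|^2I\,dy>0 .
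\]
So one of the packets $\psi_\omega$, $J\psi_\omega$ has the required sign.
\end{proof}

We now remove the part of $\cK_a(\psi)$ outside the kernel, by splitting a packet into many weak copies.

\begin{prop}\label{prop:pulse}
Let $K\subset\cM$ be compact. There is $C_K$ with the following property. For $\varepsilon>0$, $a\in K$ and $b\in\cN$ with $|b|\le1$, there is a solution of $\psi_{\tau\tau}+\cL\psi=0$ that satisfies \eqref{shell}, with constants independent of $a$ and $b$, and
\begin{enumerate}
\item $\|\cK_a(\psi)-(Z_a[b],0)\|_{L^2}\le\varepsilon$;
\item $\|N(\psi)\|_{L^1_\tau L^2_y}\le C_K|b|$;
\item $\|\partial\psi(\tau)\|_{L^\infty}\le\varepsilon|\tau|^{-1/2}$ for $|\tau|\ge C_{K,\varepsilon}$.
\end{enumerate}
\end{prop}

\begin{proof}
By compactness it suffices to work in a compact neighbourhood, independent of $\varepsilon$, of a point $a^\circ$. By Lemma~\ref{lem:sign} and the separation theorem, there are packets $\psi^1,\dots,\psi^m$ such that $0$ is an interior point of the convex hull of the $k_{a^\circ}(\psi^l)$.

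Keep their $(\omega,\varphi,g)$ fixed and vary $a$. Identify the tangent planes for nearby values of $a$ by the shortest rotation. Then $\cD$ varies continuously by bounded operators, and \eqref{shell} holds uniformly. Hence $\cK_a(\psi^l)$ and $k_a(\psi^l)$ are continuous in $a$. For $a$ near $a^\circ$ we can thus write
\[
Z_a[b]=\sum_lc_lk_a(\psi^l),\qquad 0\le c_l\lesssim|b| .
\]
With $S\geq1$ and $M$ to be chosen, set
\[
\psi(\tau)=\sum_{j=1}^M\sum_{l=1}^m(c_l/M)^{1/2}\psi^l(\tau-\tau_{jl}),\qquad\tau_{jl}=(jm+l)S .
\]

For any two times $\tau',\tau''$ we have $\jb y\jb{|\tau-\tau'|-|y|}\jb{|\tau-\tau''|-|y|}\gtrsim|\tau'-\tau''|$. By \eqref{shell}, the cross term in $N$ of two packets centred at these times is therefore at most
\[
C|\tau'-\tau''|^{-5/4}\jb y^{-7/4}\jb{|\tau-\tau'|-|y|}^{-10}.
\]
Its $L^1L^2$ norm is $O(|\tau'-\tau''|^{-5/4})$. So all cross terms together contribute $O(|b|S^{-5/4})$, uniformly in $M$. This proves (2), and also
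\[
\cK_a(\psi)=\sum_lc_le^{-lS\cD}\frac1M\sum_{j=1}^Me^{-jmS\cD}\cK_a(\psi^l)+O(S^{-5/4}).
\]

Fix $S$ so that the last term is at most $\varepsilon/2$. The fixed space of $e^{-mS\cD}$ is $\ker\cD$, because $\cD$ has no other eigenvalue. By the mean ergodic theorem, the inner averages converge to $(k_a(\psi^l),0)$. So (1) holds for large $M$. A given $M$ works for an open set of $a$ and for all $b$, so finitely many values of $M$ suffice.

For $|\tau|\ge2\max\tau_{jl}$, summing \eqref{shell} gives $|\partial\psi|\lesssim M^{-1/2}|\tau|^{-1/2}$. This is (3) if all our values of $M$ are large.
\end{proof}

\section{Approximate solution, part II: the inductive construction}

\subsection{Choice of the constants}
Choose increasing compact sets $K_k\subset\cM$, $k\ge0$, and numbers $1\ge\delta_k\downarrow0$. We require that $K_k$ contain the $\delta_k$-neighbourhood of $\gamma([0,k+2])$, and that
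\begin{equation}\label{deltak}
\|\nabla(Q_a-Q_{\tilde a})\|_{L^2}\le(k+1)^{-1}\quad\text{for }a,\tilde a\in K_k,\ |a-\tilde a|\le\delta_k .
\end{equation}
Below, $C_k$ denotes constants that depend only on $k$, $\gamma$ and $K_{k+1}$. Finitely many occur for each $k$. Choose decreasing sequences $\kappa_k$, then $\eta_k$ with $1/\eta_k\in\mathbb N$, and then $\varepsilon_k$, so that for all these constants
\begin{equation}\label{order}
C_k\sqrt{\kappa_k}\le\delta_k/10,\qquad C_k\eta_k\le\kappa_k,\qquad\varepsilon_k=\eta_{k+1}^2 .
\end{equation}

Finally choose times $T_k$, with $1/T_k\in\mathbb N$, $T_0$ small and $T_{k+1}\le T_k/10$, subject to two conditions.
\begin{itemize}
\item[(T1)] For $j\le k+1$, the numbers $C_j$ and $1/\varepsilon_j$ are at most $T_k^{-1/100}$. So are the finitely many constants that we use from Proposition~\ref{prop:pulse} for $(K_j,\varepsilon_j)$.
\item[(T2)] $T_k$ lies below the threshold given by Lemma~\ref{lem:avg}.
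\end{itemize}
That threshold will be uniform over all sequences satisfying (T1), so the choice is not circular.

A time $t\in(T_{k+1},T_k]$ has \emph{level} $k$. In an estimate at time $t$, the letter $k$ always denotes the level of $t$. The \emph{grid} consists of the times with $1/t\in\eta_k\mathbb Z$. A \emph{cycle} is an interval between consecutive grid times. On a cycle of level $k$ we have $\int\ell\,dt=\eta_k$, and $\lambda,\ell,v$ vary by bounded factors.

Choose a smooth function $s(t)$, strictly decreasing on $(0,T_0]$ and zero afterwards, with $s(T_k)=k$ and $|s^{(j)}|\lesssim_jt^{-j}$ for $j\geq1$. Let $\alpha(t)\in\cM$ be the coefficient vector of $\gamma_{s(t)}$.

\subsection{The slow wave}
The profile has the tail $\iota(c(t)/z)$, where $c=\lambda\alpha_1$. This tail is not in $L^2$, and we complete it to a linear wave. Extend $c$ and $c\log\lambda$ by zero to $t\le0$, and put
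\[
\Phi(t,r)=\frac1\pi\int_0^\pi\Big[c(t+r\cos\phi)\log(r\sin^2\phi)-(c\log\lambda)(t+r\cos\phi)\Big]d\phi,
\]
\[
G=\big(1-\chi(r/\lambda)\big)\,\iota\big(\bar z\,\Phi_r/r-c(t)/z\big).
\]
An integration by parts in $\phi$ shows that $\Box\Phi=0$ for $r>0$; this is a classical formula of Poisson. Hence $\Box G=-\iota(c''/z)$ for $r\ge2\lambda$.

The integrals of $\cos\phi$ and $\cos\phi\log\sin\phi$ over $(0,\pi)$ vanish. By Taylor's formula, $(\Phi_r-c/r)/r$ is therefore an integral, with bounded weights, of the quantities
\[
c''(t')\log\big(r\sin^2\phi/\lambda(t')\big),\qquad c''(t'),\qquad (2c'\ell+c\ell')(t'),
\]
at times with $|t'-t|\le r$. Differentiating this representation gives
\begin{equation}\label{Gnear}
|\partial_t^i\nabla^jG|\le C_k\lambda\ell^{2+i}r^{1-j}\log(2+r/\lambda)\qquad\text{for }r\le2t^2,\ i,j\le2 .
\end{equation}

\subsection{The ansatz}
Fix a starting time $t_*=T_n$, $n\geq1$. Let $t_1<t_2<\cdots$ be the grid times in $(t_*,T_0]$. Write $\lambda_i,\ell_i,v_i$ for the values at $t_i$, and put $w_i=\lambda_i^{9/10}$.

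Let $t_i$ have level $k$, and let $a^i\in K_k$ and $b^i\in\cN$ be given, with $|b^i|\le1$. Take $\psi$ from Proposition~\ref{prop:pulse} for $(K_k,\varepsilon_k,a^i,b^i)$. The $i$-th \emph{pulse} is
\[
\psi_i(t,x)=\sqrt{v_i}\,\chi_i(t,x)\,\psi\Big(\frac{t-t_i}{\lambda_i},\frac x{\lambda_i}\Big).
\]
Here $\chi_i$ is a product of two smooth cutoffs with the natural derivative bounds. The first equals $1$ for $\big||t-t_i|-r\big|\le w_i$ and $0$ for $\big||t-t_i|-r\big|\ge2w_i$. The second equals $1$ for $t\le3t_i$ and $0$ for $t\ge4t_i$. The pulse is tangent to $Q_i=Q_{a^i}(x/\lambda_i)$.

Suppose that the first $m$ pulses are given. We use parameters $a(t)\in\cM$, $\varpi(t)\perp\bn$ and $\beta(t)\in\cN$. With $y=x/\lambda$, put
\begin{gather*}
Q=Q_a(y),\qquad \Lambda=|\nabla_xQ|^2,\qquad \Psi=\sum_{i\le m}\psi_i,\qquad W=G+\Psi,\\
Y=Q+W,\qquad U=Y/|Y|,\qquad V=|Y|^{-1}P_UW_t,\qquad \cR=\exp(\varpi\times\cdot\,),\\
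\zeta=\alpha'-\ell(a-\alpha)+\beta,\qquad Z=(Z_a[\zeta]-\ell\,y\cdot\nabla Q_a)(y),\qquad\Omega=\cR(Q\times Z).
\end{gather*}
Thus $U$ is the approximate solution, $V$ is the velocity of the waves, and $Z$ is the intended velocity of the profile. By \eqref{tail}, the tail of $Z$ is exactly $\iota(c'/z)$. For a solution $u$, define
\[
h=u-U,\qquad\ti=h-(\cR-1)Q,\qquad p=u_t-V-\Omega\times u .
\]
We determine $a$ and $\varpi$ by requiring that $\ti(t,\lambda\,\cdot)$ satisfy \eqref{orth}. To determine $\beta$, introduce the slow force
\begin{multline}\label{Fs}
F_s=\chi(r/t^2)\Big[P_Q\big(\Box G-\Lambda G+Z_t-Z_a[\beta'](y)\big)\\
+2\partial_j(Q\cdot G)\partial_jQ+(\varpi'\cdot Q)\,Q\times Z\Big]+Z_a[\beta'](y).
\end{multline}
The square bracket does not depend on $\beta'$. On each cycle, let $\beta$ solve the linear ordinary differential equation
\begin{equation}\label{beta}
\int F_s\cdot Z_a[b](y)\,dx=0\qquad\text{for all }b\in\cN ,
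\end{equation}
starting from $\beta=0$. So $\beta$ records the velocity drift accumulated during the cycle, and the next pulse will cancel it. The functions $\beta,Z,\Omega,p$ jump at grid times, and we take them right continuous.

Let $u^m$ be the solution with the following smooth data at $t_*$. On $B_{4T_0}$ they equal $(U,V+\Omega\times U)$, with $a=\alpha$ and $\varpi=\beta=0$. Across $4T_0\le r\le8T_0$ they are cut off to $(\bn,0)$, by linear interpolation followed by projection to $T\Sp$. Finally, put
\[
\sigma(t,R)=\max\big\{t,\ \tfrac1{10}t+\tfrac45(t+R)\big\}.
\]
Then $\frac45(t+R)\le\sigma\le t+R$, and $\sigma=t$ for $R\le t/8$. Along a line on which $t+R$ is constant, $\sigma$ increases with $t$ at rate at least $1/10$.

\begin{prop}\label{prop:main}
The pairs $(a^i,b^i)$ can be chosen successively so that, whenever $t_{m+1}\le T_0$, the solution $u^m$ is smooth on $[t_*,t_{m+1}]\times\R^2$ and satisfies
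\begin{gather}
|a-\alpha|\le\delta_k,\qquad|\varpi|\le\lambda^{1/2},\qquad|\beta|\le\ell,\label{H1}\\
\int_{B_R}|p|^2+|\nabla\ti|^2\le v(\sigma(t,R))^2\qquad\text{for }t/8\le R\le4T_0-t.\label{H2}
\end{gather}
\end{prop}

The proof is by induction on $m\geq0$, and it ends in Section~\ref{sec:end}. For $m\geq1$, put $t_m'=t_m-10w_m$ and define
\begin{equation}\label{feedback}
a^m=a(t_m'),\qquad b^m=\beta(t_m')/\ell(t_m'),
\end{equation}
using the parameters of $u^{m-1}$. The pulse $\psi_m$ vanishes for $t+r\le t_m-2w_m$, so $u^m=u^{m-1}$ in this cone. The parameters depend on the solution only through its values on $r\le\lambda(t)$. Hence $u^m$ and $u^{m-1}$ have the same parameters on $[t_*,t_m']$. In particular, the rule \eqref{feedback} holds for $u=u^m$ and all its pulses.

We now run a continuity argument for $u$. Until Section~\ref{sec:end}, assume that $u$ is smooth and that \eqref{H1}, \eqref{H2} hold on $[t_*,t^*]$, where $t^*<t_{m+1}$.

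\subsection{Bounds for the ansatz}\label{sec:bounds}
Put $\lb=\lambda(t+r)$ and $\rho=r+\lambda(t)$. Then $\rho\gtrsim\lb$, because $\lb\sim\lambda$ for $r\le t^2$ and $\lb\ll r$ otherwise. We write $A\la B$ if $A\le C(t+r)^{-C}B$ for an absolute constant $C$. For norms over a region $t+r\le L$ the permitted loss is $CL^{-C}$, and for functions of $t$ it is $Ct^{-C}$. By (T1), this notation absorbs all constants that depend on the level. Note that $t^{-C}\lambda(t)\la\lb$.

Let $m_i$ equal $\jb{(|t-t_i|-r)/\lambda_i}^{-10}$ on the support of $\chi_i$ and zero elsewhere, and let $\mu=\sum_im_i$. On that support, $t_i\sim t+r$, $\lambda_i\lesssim\lb$ and $r+\lambda_i\sim\rho$. At most two supports meet at any point, and where two meet we have $\rho^{-1}\la1$. From the formula for $G$ and from \eqref{shell},
\begin{equation}\label{Wb}
|G|\la\lb\rho,\quad|\partial G|\la\lb,\quad|\psi_i|\la\lb\rho^{-1/2}m_i,\quad|\partial\psi_i|\la\rho^{-1/2}m_i .
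\end{equation}
In particular $|W|\la\lb^{1/2}$.

\begin{lem}\label{lem:mod}
We have
\begin{equation}\label{mod}
|a'-\zeta|+|\varpi'|\le C_k\lambda^{-1}\|p\|_{L^2(B_\lambda)}+\ell\lambda^{1/3} .
\end{equation}
Consequently $|a'|+|\varpi'|\le C_k\ell$, $|\beta'|\le C_k\ell^2$ and $|\beta|\le C_k\eta_k\ell$. Moreover $F_s=\ell^2f(t,y)$, where
\begin{equation}\label{fclass}
|f|+|\nabla_yf|\le C_k\jb y^{-2},\qquad f\perp\ker_{L^2}\cL .
\end{equation}
\end{lem}

\begin{proof}
We have $Q_t=Z+Z_a[a'-\zeta]$, $U_t=V+|Y|^{-1}P_UQ_t$ and $\Omega\times\cR Q=\cR Z$. Hence
\begin{equation}\label{ht}
\ti_t=p-\cR Z_a[a'-\zeta]-\cR'Q+O\big(C_k(\ell+|a'|)(|W|+|\ti|)\big).
\end{equation}
By \eqref{circle}, $\|\ti(\lambda\,\cdot)\|_{L^2(B_1)}\le C_kv$. The fields in $\cJ_a$ are real analytic, so their Gram matrix with weight $\chi(2|y|)$ is invertible. Differentiating \eqref{orth} now gives \eqref{mod}. The same invertibility shows that $a$ and $\varpi$ continue smoothly and uniquely as long as $u$ does and \eqref{H1}, \eqref{H2} hold.

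By \eqref{tail}, $Z_t-Z_a[\beta']$ equals $(1-\chi(|y|))\iota(c''/z)$ up to $O(C_k\ell^2\jb y^{-2})$. This tail cancels against $\Box G$. Now use \eqref{Gnear}, $Q\cdot G=(Q-\bn)\cdot G$ and $\varpi'\cdot Q=\varpi'\cdot(Q-\bn)$. We find that the bracket in \eqref{Fs} and its $y$-gradient are at most $C_k\ell^2\jb y^{-2}$ for $r\le2t^2$. The remaining claims follow from \eqref{beta}.
\end{proof}

Between grid times we therefore have
\begin{equation}\label{Qb}
|Q-\bn|+|Q_t|+|\Omega|+|\Omega_t|\la\lb/\rho,\qquad|\nabla Q|+|\nabla Q_t|+|\nabla\Omega|\la\lb/\rho^2 .
\end{equation}
On the support of $\psi_i$ we also have $|\nabla Q_i|\la\lb/\rho^2$ and
\begin{equation}\label{frozen}
|Q-Q_i|+\rho|\nabla(Q-Q_i)|+|W-\psi_i|\la\lb^{9/10}.
\end{equation}
The bound for $W-\psi_i$ follows from \eqref{Wb}. If $r\ge t_i^2$, the other two bounds hold for $Q-\bn$ and $Q_i-\bn$ separately. If $r\le t_i^2$, then \eqref{feedback} gives $|a-a^i|+|\lambda/\lambda_i-1|\la r+w_i$, and \eqref{frozen} follows from \eqref{tail}. Here the bound for $a'$ is needed on $[t_*,\max(t^*,t_m')]$. On $[t_*,t_m']$ it is known from $u^{m-1}$.

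All errors will be measured against the function
\[
\fs=\rho^{-3/2}\mu+\lb^{1/2}\rho^{-1}.
\]
We have $\|\rho^{-3/2}m_i(t)\|_{L^2}\lesssim\lambda_i^{1/2}(|t-t_i|+\lambda_i)^{-1}$ and $\|\rho^{-1}\|_{L^2(B_1)}\lesssim t^{-1/2}$. Integrating in time and summing a geometric series in $i$ gives, for $\theta\ge0$ and $L\le4T_0$,
\begin{equation}\label{sint}
|f|\la\lb^\theta\fs\quad\Longrightarrow\quad\|f\|_{L^1_tL^2_x(t+r\le L)}\la\lambda(L)^{\theta+1/2}.
\end{equation}

\subsection{The error of the approximate solution}
Put $\cV=V+\Omega\times U$ and
\[
F=P_U\big(V_t+\Omega_t\times U+\Omega\times\cV-\Delta U\big).
\]
Let $N_i$ be the expression \eqref{N}, formed with $Q_i$ and $\psi_i$ in the variable $x$, and restricted to the window $|t-t_i|\le\lambda_i^{1/2}$.

\begin{lem}\label{lem:F}
We have $\big\|F-F_s-\sum_iN_i\big\|_{L^1_tL^2_x(t+r\le L)}\la\lambda(L)^{7/5}$.
\end{lem}

\begin{proof}
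Put $\nu=\frac12(|Y|^2-1)$. Differentiating $Y/|Y|$ twice and using $P_UQ=-P_UW$, we find
\begin{align*}
F={}&|Y|^{-1}P_U(\Box W-\Lambda W)+\Omega_t\times U+(\Omega\cdot U)\,U\times\cV\\
&+|Y|^{-3}P_U\big[2\partial_j\nu\,\partial_jY-\nu_tW_t-(\nu_t-W\cdot Q_t)Y_t\big].
\end{align*}
By \eqref{sint} we may discard terms that are $\la\lb^{9/10}\fs$. Recall that $|W|+|\varpi|\la\lb^{1/2}$. So in any term that is $\la\lb^{1/2}\fs$, we may replace $U,|Y|,\cR$ by $Q,1,1$.

{\it (1) The linear pulse terms.} By \eqref{L}, up to derivatives of $\chi_i$,
\[
P_U(\Box\psi_i-\Lambda\psi_i)=(|\nabla Q_i|^2-\Lambda)P_U\psi_i+2(\nabla Q_i\cdot\nabla\psi_i)P_U(Q_i-Q-W).
\]
We have $|\nabla Q_i||\nabla\psi_i|\la\rho^{-3/2}m_i$. By \eqref{frozen}, only $-2(\nabla Q_i\cdot\nabla\psi_i)\psi_i$ remains. Derivatives of the first cutoff contribute $O(\lambda_i^{10})$, by \eqref{shell}. Derivatives of the second have norm $\la\lambda_i^{1/2}$. They occur only if $3t_i\le L$, and then $\lambda_i^{1/2}\le\lambda(L)^{3/2}$.

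{\it (2) The terms containing $\nu$.} Since $\nu=Q\cdot G+\sum_i(Q-Q_i)\cdot\psi_i+\frac12|W|^2$, we have
\[
\Big|\partial\nu-\partial(Q\cdot G)-\sum_i\psi_i\cdot\partial\psi_i\Big|\la\lb^{9/10}\rho^{-1/2}\mu+\lb^2\rho,\qquad|\partial\nu|\la\frac{\lb^{9/10}\mu+\lb^2}\rho .
\]
Also $|\partial W|+|Q_t|+|\cV|\la\rho^{-1/2}\mu+\lb/\rho$. The product of this with $|\partial\nu|$ can be discarded. So can its product with $|W\cdot Q_t|+|\Omega\cdot U|\la\lb^{3/2}/\rho$. Of the term $2\partial_j\nu\,\partial_jQ$ there remains only
\[
2\partial_j(Q\cdot G)\partial_jQ+2\sum_i(\psi_i\cdot\partial_j\psi_i)\partial_jQ_i .
\]

{\it (3) The slow terms.} After the replacements above, $\Omega_t\times U$ becomes $P_QZ_t+(\varpi'\cdot Q)\,Q\times Z$.

The surviving terms are $F_s$ without its cutoff and the $N_i$ without their windows. For $r\ge t^2$, the bracket in \eqref{Fs} is $\la\lb^2$. The $i$-th quadratic term is $\la\lb^2\rho^{-3}m_i$. Outside its window we have $\rho^{-1}\la\lb^{-1/2}$ on its support, so there it can be discarded too.
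\end{proof}

\section{Technical preparations: bounds for the correction}\label{sec:energy}

\subsection{The energy inequality}
Put
\begin{gather*}
\vartheta=U_t-\cV=|Y|^{-1}P_UQ_t-\Omega\times U,\qquad Mh=\Omega_t\times h+\Omega\times(\Omega\times h),\\
\Lambda_u=|\nabla u|^2-|u_t|^2,\qquad\Lambda_*=|\nabla U|^2-|\cV|^2-V\cdot\vartheta .
\end{gather*}
The vector whose tangential part defines $F$ has normal part $\Lambda_*U$. So between grid times, \eqref{WM} gives the exact identities
\begin{align}
h_t&=p+\Omega\times h-\vartheta,\label{heq}\\
p_t&=\Delta h+\Lambda_*h+(\Lambda_u-\Lambda_*)u-\Omega\times p-Mh-F,\label{peq}\\
\Lambda_u-\Lambda_*&=2\nabla U\cdot\nabla h+|\nabla h|^2-2\cV\cdot(p+\Omega\times h)-|p+\Omega\times h|^2+V\cdot\vartheta .\label{Lam}
\end{align}
We also have $p\cdot u=-V\cdot h$ and $h\cdot U=-\frac12|h|^2$. Since $Q+h=\cR Q+\ti$, the latter identity gives
\begin{equation}\label{normal}
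\big|h\cdot Q+\tfrac12|h|^2\big|=\big|\ti\cdot\cR Q+\tfrac12|\ti|^2\big|\lesssim|W||h| .
\end{equation}

Fix $t\le t^*$ and $t/8\le R\le4T_0-t$. Write $\sigma=\sigma(t,R)$ and $L=t+R$. Let $\mathcal T$ be the truncated cone $\{t_*\le t'\le t,\ t'+r\le L\}$.

\begin{lem}\label{lem:h}
We have $\|h(t)\|_{L^2(B_R)}\lesssim\sigma v(\sigma)$ and $|\varpi|\la\lambda$. Put
\[
e=|p|+|\nabla\ti|+|\varpi||\nabla Q|+|h|/\rho .
\]
Then $\|e\|_{L^\infty L^2(\mathcal T)}\la\lambda(\sigma)$. Moreover, every density that is
\begin{equation}\label{negl}
\la(\lb^{9/10}+|h|)\,\fs\,e+\lb e^2
\end{equation}
has integral $O(\lambda(\sigma)^{21/10})$ over $\mathcal T$.
\end{lem}

\begin{proof}
By \eqref{heq}, $\partial_t|h|^2=2h\cdot(p-\vartheta)$. We have $|\vartheta|\le C_kv/\rho$, so $\|\vartheta\|_{L^2(B_1)}\le C_kt^{-1/2}v$. Integrating over $\mathcal T$ and using \eqref{H2} gives the first bound.

On the annulus $t/16\le r\le t/8$ we have $|h-\ti|\gtrsim|\varpi|$. So \eqref{circle} gives $|\varpi|\le C_kt^{-1/2}v$. Now use \eqref{circle} for $r\le t/8$ and the trace theorem for $r\ge t/8$. This gives
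\[
\|h(t,r\,\cdot)\|_{L^2(\mathbb S^1)}\la\lambda(\sigma(t,r))\big(1+\log_+(\lambda/r)\big),
\]
and the bound for $e$ follows. Since $\fs$ is radial, the proof of \eqref{sint} also shows that $\|fh\|_{L^1L^2(\mathcal T)}\la\lambda(\sigma)\lambda(L)^{1/2}$ whenever $|f|\la\fs$.

The integral of \eqref{negl} is therefore $\la\lambda(L)^{7/5}\lambda(\sigma)+\lambda(L)^{1/2}\lambda(\sigma)^2$. We conclude using $\lambda(L)\le\lambda(\sigma)^{4/5}$.
\end{proof}

We call the densities \eqref{negl} \emph{negligible}. With $\chi_\flat=\chi(16r/t)$, define
\begin{gather*}
\cE(t,R)=\frac12\int_{B_R}|p|^2+|\nabla h|^2-\chi_\flat\Lambda|h|^2,\\
X(t)=\frac1v\big\|\lambda\rho^{-2}\ti\big\|_{L^2(B_{t/8})}+\frac1{\ell v^2}\Big|\int_{B_{t/8}}F_s\cdot p\,dx\Big| .
\end{gather*}
Let $A_i(t)$ be $-\iint_{t'\le t}N_i\cdot p$, plus the jump of $\frac12\|p\|^2_{L^2(B_{t_i/8})}$ at $t_i$ if $t_i\le t$. This is the work done by the $i$-th pulse together with the resetting of $\beta$. The jump of $p$ is
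\begin{equation}\label{jump}
p(t_i)-p(t_i-)=\big[\cR\big(Q\times Z_a[\beta(t_i-)]\big)\big]\times u,\qquad|\beta(t_i-)/\ell_i-b^i|\la w_i .
\end{equation}
By \eqref{circle}, Lemma~\ref{lem:mod} and Proposition~\ref{prop:pulse}(2), we have the crude bounds
\begin{equation}\label{crude}
X\le C_k,\qquad\|p(t_i)-p(t_i-)\|_{L^2}\le C_k\eta_kv_i,\qquad|A_i(t)|\le C_k\eta_kv_i^2 .
\end{equation}

\begin{lem}\label{lem:energy}
Let $j$ denote the level of $t'$, and let $d(t')$ be the distance from $t'$ to the grid. Then
\[
\cE(t,R)\le\int_{t_*}^t\Big(C_jX+\frac{C\eta_j^2}{\sqrt{\ell d}}\Big)\ell v^2\,dt'+\sum_iA_i(t)+\sigma^{1/4}v(\sigma)^2 .
\]
\end{lem}

\begin{proof}
Let $\mathfrak e$ be the density of $\cE$. By \eqref{heq} and \eqref{peq}, $\partial_t\mathfrak e-\operatorname{div}(p\cdot\nabla h)$ is the sum of
\begin{align*}
(I)&=-F\cdot p,\\
(II)&=(\Lambda_*-\chi_\flat\Lambda)\,p\cdot h-p\cdot Mh,\\
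(III)&=-(\Lambda_u-\Lambda_*)\,V\cdot h,\\
(IV)&=\nabla h\cdot(\nabla\Omega\times h)-\tfrac12\partial_t(\chi_\flat\Lambda)|h|^2-\nabla h\cdot\nabla\vartheta+\chi_\flat\Lambda\,h\cdot\vartheta .
\end{align*}
We integrate over $\mathcal T$. The initial energy is zero. The lateral flux has the favourable sign, because $\chi_\flat$ vanishes on the lateral boundary. The jumps of $p$ have norm $\la\lambda_i^2$ outside $B_{t_i/8}$, so those parts can be ignored.

{\it (1) The term $(I)$.} By Lemmas~\ref{lem:F} and \ref{lem:h}, we may replace $F$ by $F_s+\sum N_i$ at the cost $O(\lambda(\sigma)^{21/10})$. Outside $B_{t'/8}$, the density $F_s\cdot p$ is negligible. The rest is accounted for by $X$ and the $A_i$.

{\it (2) The term $(II)$.} By \eqref{Wb} and \eqref{Qb}, each of
\[
|\nabla Q||\partial W|,\qquad|\partial W|^2,\qquad\Lambda|W|,\qquad(1-\chi_\flat)\Lambda,\qquad\lb/\rho
\]
is $\la\fs$. Hence $|\Lambda_*-\chi_\flat\Lambda|+|M|\la\fs$, and $(II)$ is negligible.

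{\it (3) The term $(III)$.} We have $|V|(|\nabla U|+|\cV|)\la\fs$ and $|V|^2|\vartheta|\la\lb\fs/\rho$. By \eqref{Lam} and $|h|\le2$, it follows that
\[
|(III)|\lesssim|\partial\Psi|\,\big(|p|^2+|\nabla\ti|^2\big)
\]
up to negligible terms. The times $|t'-t_i|\le4w_i$ contribute $\la\lambda_i^{12/5}$ for the $i$-th pulse. At other times we use Proposition~\ref{prop:pulse}(3).

For $r\le t'/8$, only pulses of level at least $j-1$ are present, so $|\partial\Psi|\lesssim\eta_j^2\sqrt{\ell/d}$. This gives the second integrand in the statement.

For $r\ge t'/8$ we have $|\partial\Psi|\lesssim(t'+r)^{-3/2}$. Put $\sigma'=\sigma(t',L-t')$. Summing \eqref{H2} over dyadic annuli bounds this part by $C\int\sigma'^{-3/2}v(\sigma')^2\,dt'\lesssim\sigma^{1/2}v(\sigma)^2$.

{\it (4) The term $(IV)$.} In this step we write $t$ for the integration variable. Put $\vartheta_0=Q_t-\Omega\times Q$. Then
\[
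|\vartheta-\vartheta_0|\la\lb|W|/\rho,\qquad |\nabla(\vartheta-\vartheta_0)|\la\lb\fs ,
\]
so we may replace $\vartheta$ by $\vartheta_0$. The terms containing $\partial_t\chi_\flat$ or $(1-\chi_\flat)\nabla\Omega\times h$ are negligible.

The gradients of $Q_t$, $\Omega\times Q$ and $Z$ have norm at most $C_jv/t$ in $L^2(r\ge t/16)$. On the support of $\nabla\chi_\flat$, the functions $h/t$ and $\ti/t$ have $L^2$ norm at most $C_jt^{-1/2}v$. Also $\int|\nabla\chi_\flat||\nabla Q||\Omega|\le C_jv^2$. Consider the term $(1-\chi_\flat)\nabla h\cdot\nabla\vartheta_0$, and all terms below in which a derivative falls on $\chi_\flat$. Their spatial integrals are thus at most $C_jt^{1/2}\ell v\cdot v(\sigma)$, and their time integrals are $O(\sigma^{1/3}v(\sigma)^2)$. We write $\equiv$ for equality modulo these terms and negligible ones.

Differentiating $\Delta Q=-\Lambda Q$ gives $(\Delta+\Lambda)Q_t=-\Lambda_tQ$. By \eqref{normal},
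\[
\int\chi_\flat\big(-\nabla h\cdot\nabla Q_t+\Lambda h\cdot Q_t-\tfrac12\Lambda_t|h|^2\big)\equiv-\int\chi_\flat\Lambda_t\big(h\cdot Q+\tfrac12|h|^2\big)\equiv0 .
\]
What remains of $\int(IV)$ is
\[
\mathcal I(Q,h)=\int\chi_\flat\big[\nabla h\cdot(\nabla\Omega\times h)+\nabla h\cdot\nabla(\Omega\times Q)-\Lambda h\cdot(\Omega\times Q)\big].
\]
An integration by parts, using only $\Delta Q=-\Lambda Q$, gives
\[
\mathcal I(Q,h)\equiv\int\chi_\flat\nabla(Q+h)\cdot\nabla\big(\Omega\times(Q+h)\big).
\]
The same holds for the pair $(\cR Q,\ti)$, which has the same sum. So $\mathcal I(Q,h)\equiv\mathcal I(\cR Q,\ti)$. Finally, $\Omega\times\cR Q=\cR Z$, and $Z$ is a Jacobi field. By \eqref{L} and \eqref{normal},
\[
\mathcal I(\cR Q,\ti)\equiv\int\chi_\flat\big[\nabla\ti\cdot(\nabla\Omega\times\ti)-(\nabla Q\cdot\nabla Z)|\ti|^2\big]\le C_jX\ell v^2 .\qedhere
\]
\end{proof}

\subsection{Averaging}
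The bounds \eqref{crude} are not small enough to be summed over the cycles. We improve them by compactness.

\begin{lem}\label{lem:avg}
For each $k$ there is a threshold with the following property, uniformly in $t_*$, $m$, $t^*$ and all sequences $(T_j)$ satisfying {\rm(T1)}. If $T_k$ lies below it, then
\begin{enumerate}
\item $|I|^{-1}\int_IX\le\eta_k$ for every cycle $I\subset[t_*,t^*]$ of level $k$;
\item $A_i(t)\le3\varepsilon_kv_i^2$ for every $t_i$ of level $k$ with $t_i+\lambda_i^{1/2}\le t\le t^*$.
\end{enumerate}
\end{lem}

\begin{proof}
Otherwise there is a sequence of counterexamples, all of level $k$, at times tending to zero.

{\it Step 1: base points.} If (2) fails, let $t^n$ be the offending time $t_i$.

If (1) fails, remove from the cycle $I$ the neighbourhoods of its endpoints of size $\lambda^{1/2}$. On the remaining interval, let $t^n$ minimise a primitive of $X-\eta_k/2$. This primitive increases by at least $\eta_k|I|/4$ from $t^n$ to the right endpoint. Since $X\le C_k$, that endpoint is at distance $\gtrsim_k|I|\gg\lambda$ from $t^n$. So for every fixed $S$ and large $n$,
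\begin{equation}\label{pliss}
\frac1S\int_0^SX\big(t^n+\lambda(t^n)\tau\big)\,d\tau\ge\eta_k/2 .
\end{equation}

{\it Step 2: the limit equation.} Evaluate $\lambda$ and $v$ at $t^n$, and use the variables $\tau=(t-t^n)/\lambda$, $y=x/\lambda$. Put $p_n=\lambda p/v$ and $h_n=\ti/v$. By \eqref{H2}, $\|p_n\|_{L^2}^2+\|\nabla h_n\|_{L^2}^2\le1+o(1)$ on discs that exhaust the plane.

Pass to a subsequence along which $a(t^n)\to a\in K_k$. In case (2), we may also assume that $b^i\to b$, and that the solutions chosen in Proposition~\ref{prop:pulse} converge in $C^\infty_{loc}$ to some $\psi$. By the uniform bounds \eqref{shell}, their forces converge to $N(\psi)$ in $L^1L^2$, and
\begin{equation}\label{Klim}
\|\cK_a(\psi)-(Z_a[b],0)\|_{L^2}\le\varepsilon_k .
\end{equation}
In case (1), no pulse meets a given compact set of $(\tau,y)$ for large $n$, and we put $\psi=0$, $b=0$.

By \eqref{ht} and \eqref{mod}, $\partial_\tau h_n-p_n$ is a bounded element of $\cJ_a$, up to $o(1)$ in $L^2_{loc}$. Next, test \eqref{peq} against $\phi_n=P_{Q_{a(t^n)}}\phi$, where $\phi\in C_c^\infty(\R^2;\R^3)$. On compact sets, in the rescaled variables, we have the following bounds:
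\begin{itemize}
\item $h=O(\lambda^{9/10})$ in $H^1$, and $\lambda^2(\Lambda_*-\Lambda)=O(\lambda^{1/3})$ in $L^\infty$;
\item $\lambda^2(\Lambda_u-\Lambda_*)$ is $O(\lambda^{9/10})$ in $L^2$ plus $O(\lambda^{9/5})$ in $L^1$, by \eqref{Lam};
\item $u\cdot\phi_n$ is bounded, and is $O(\lambda^{1/3})$ in $L^2$.
\end{itemize}
Also $(\Delta+\Lambda)h=(\Delta+\Lambda)\ti$. With Lemma~\ref{lem:F} we obtain, apart from the jump at $\tau=0$,
\[
\partial_\tau\jb{p_n,\phi_n}=\big\langle h_n,(\Delta+|\nabla Q_a|^2)\phi_n\big\rangle-\jb{N(\psi),\phi_n}+o(1)\quad\text{in }L^1_{loc}(d\tau).
\]
The normal components of $p_n$ and $h_n$ tend to zero in $L^1_{loc}$, by $p\cdot u=-V\cdot h$ and \eqref{normal}.

By equicontinuity, a subsequence of $(p_n,h_n)(\tau)$ converges weakly for every $\tau$, and also at $0-$. The limit is a pair of tangent fields $(p_\infty,h_\infty)$, and $h_\infty$ satisfies \eqref{orth}. By \eqref{circle}, $\jb y^{-2}h_n(\tau)$ converges strongly in $L^2$. The pair $\Xi=(p_\infty,\cA h_\infty)$ has $L^2$ norm at most $2$. Using \eqref{jump}, we see that it solves
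\[
\Xi_\tau=\cD\,\Xi-(N(\psi),0)\quad\text{for }\tau\neq0,\qquad\Xi(0)-\Xi(0-)=(Z_a[b],0).
\]
Since $C_c^\infty$ is a core for $\cD$, the weak solution $\Xi$ is given by Duhamel's formula.

{\it Step 3: case (2).} The ratios $A_i/v_i^2$ converge to
\[
-\int\jb{N(\psi),p_\infty}\,d\tau+\jb{p_\infty(0-),Z_a[b]}+\tfrac12\|Z_a[b]\|_{L^2}^2=\Big[\tfrac12\|\Xi(\tau)\|_{L^2}^2\Big]_{-\infty}^{+\infty}.
\]
The total increment of $e^{-\tau\cD}\Xi$ is $(Z_a[b],0)-\cK_a(\psi)$. By \eqref{Klim}, the limit is at most $2\varepsilon_k$. This is a contradiction.

{\it Step 4: case (1).} Now $\Xi(\tau)=e^{\tau\cD}\Xi(0)$. Let $\mathcal F$ be the set of functions $f$ satisfying \eqref{fclass} for the limiting value of $a$. The first condition in \eqref{fclass} defines a compact subset of $L^2$. So \eqref{pliss} and Fatou's lemma give, for every $S$,
\[
\frac1S\int_0^S\Big(\|\jb y^{-2}h_\infty\|_{L^2}+\sup_{f\in\mathcal F}|\jb{f,p_\infty}|\Big)d\tau\ge\eta_k/2 .
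\]
By Lemma~\ref{lem:coer} with $R=\infty$, the function $\jb y^{-2}h_\infty$ is the image of $\cA h_\infty$ under a compact operator. Neither term depends on the component of $\Xi$ in $\ker\cD$. Apply \eqref{RAGE}, approximating $\mathcal F$ by finite sets. The left side tends to zero as $S\to\infty$, which is a contradiction.
\end{proof}

\section{Construction of the exact solution}\label{sec:end}

\begin{proof}[Completion of the proof of Proposition~\ref{prop:main}]
{\it (1) The energy bound.} By Lemma~\ref{lem:avg} and \eqref{order}, a completed cycle $I$ of level $j$ and the completed window at its right end contribute to Lemma~\ref{lem:energy} at most
\[
C_j\eta_j^2\sup_Iv^2\lesssim\kappa_j\int_I\ell v^2 .
\]
At time $t$, at most one cycle and one window are unfinished. By \eqref{crude} they contribute $O(\kappa_kv(t)^2)$. All earlier levels satisfy $j\ge k$, and $\int_0^t\ell v^2\lesssim v(t)^2$. Hence
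\begin{equation}\label{final}
\cE(t,R)\le C\kappa_kv(t)^2+\sigma^{1/4}v(\sigma)^2 .
\end{equation}

{\it (2) Coercivity.} The function $h-\ti=(\cR-1)Q$ is annihilated by $\Delta+\Lambda$, and its gradient has norm $\la\lambda^2$ in $L^2(r\ge t/16)$. So replacing $h$ by $\ti$ changes $\cE(t,t/8)$ by $\la\lambda^3$. On $B_{t/8}$ we have $|W|\la\lambda^{4/9}$. Thus \eqref{normal} and \eqref{circle} give $\|\lambda\rho^{-2}\ti\cdot Q\|_{L^2(B_{t/8})}\la\lambda^{13/9}$.

Now \eqref{coer} gives $\cE(t,t/8)\ge-\lambda^{5/2}$. Since $t^{1/4}\le\kappa_k$ by (T1), it also gives, with \eqref{final},
\begin{equation}\label{inner}
\int_{B_{t/8}}|p|^2+|\nabla\ti|^2\le C_k\kappa_kv^2 .
\end{equation}
The integral of $|p|^2+|\nabla h|^2$ over $B_R\setminus B_{t/8}$ equals $2\cE(t,R)-2\cE(t,t/8)$. Therefore \eqref{H2} holds with an additional factor $1/4$ on the right.

{\it (3) The parameters.} By the definition of $\zeta$,
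\[
\big(\lambda(a-\alpha)\big)'=\lambda(\beta+a'-\zeta).
\]
By Lemma~\ref{lem:mod}, \eqref{inner} and \eqref{order}, the right side is at most $\frac12\delta_j\lambda'$ at times of level $j$. Integrating from $t_*$ gives $|a-\alpha|\le\delta_k/2$. The other two bounds in \eqref{H1} were improved in Lemmas~\ref{lem:mod} and \ref{lem:h}.

{\it (4) Continuation.} In the region $t+r\le4T_0$, the derivatives of $u$ differ from those of the ansatz by $O(v(4T_0))$ in $L^2$. Here the ansatz derivatives are $\nabla U$ and $V+\Omega\times u$, which are bounded on compact time intervals. For $t\le T_0$, the energy in $r\ge4T_0-t$ is at most the initial energy in $r\ge2T_0$, and this is small by \eqref{Wb} and \eqref{Qb}. So the energy on all sufficiently small discs is at most $e_1$. By Lemma~\ref{lem:cauchy}(1), $u$ continues smoothly beyond $t^*$, by an amount independent of $t^*$.

By \eqref{crude}, the jump at a grid time has norm at most $v/10$. It cannot take us from the improved bounds to equality in \eqref{H2}. Since $h=p=0$ at $t_*$, the continuity argument reaches $t_{m+1}$.
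\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:path}]
Put $t_0=T_0$. For $t_*=T_n$, let $u_n$ be the last solution given by Proposition~\ref{prop:main}. It is smooth on $[T_n,T_0]\times\R^2$ and equals $\bn$ for $r\ge9T_0$. By \eqref{Wb}, $\|\partial W(t)\|_{L^2(B_R)}\la\lambda(t+R)^{1/2}$. Hence the data satisfy
\[
E(u_n)\le4\pi d+\lambda(9T_0)^{1/3},
\]
which is less than $4\pi d+\varepsilon$ if $T_0$ is small.

A compact subinterval of $(0,T_0]$ meets only finitely many levels and pulses. On it, the bounds in part (4) above are therefore independent of $n$. By Lemma~\ref{lem:cauchy}(2) and a diagonal argument, a subsequence converges to a finite energy solution $u$ on $(0,T_0]\times\R^2$. The convergence is weak in the energy space at each time, so $E(u)<4\pi d+\varepsilon$.

Finally, let $t$ have level $k$. By \eqref{H1}, \eqref{H2} and \eqref{deltak}, for all $n>k$,
\[
\|\partial_tu_n(t)\|_{L^2(B_t)}+\big\|\nabla\big[u_n(t)-Q_{\alpha(t)}(\cdot/\lambda(t))\big]\big\|_{L^2(B_t)}\le\frac1{k+1}+\lambda(2t)^{1/3}.
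\]
By weak lower semicontinuity the same bound holds for $u$. Since $Q_{\alpha(t)}=\gamma_{s(t)}$ and $k\to\infty$ as $t\to0$, the theorem follows.
\end{proof}

\end{document}
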